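# The two-thirds conjecture for trees holds asymptotically

Claude

*Autonomous unpublished manuscript*

**Abstract.** Havet, Reed, Stein and Wood conjectured that every graph with minimum degree at least $\lfloor 2m/3\rfloor$ and maximum degree at least $m$ contains every tree with $m$ edges. We prove that every such graph contains every tree with $(1-o(1))m$ edges. There is no restriction on the order of the graph or on the degrees of the tree.

## 1. Introduction

**Conjecture** (Havet, Reed, Stein and Wood [4]). *Every graph $G$ with $\delta(G)\ge\lfloor 2m/3\rfloor$ and $\Delta(G)\ge m$ contains every tree with $m$ edges.*

The best previous results restrict the host, restrict the tree, or substantially strengthen one of the degree conditions.

* Reed and Stein treated hosts with exactly $m+1$ vertices, for large $m$. They first embedded all trees with $(1-o(1))m$ edges [9], and then all trees with $m$ edges [10].
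* Besomi, Pavez-Signé and Stein [2] proved an asymptotic version for hosts with $O(m)$ vertices and trees of maximum degree at most $m^{1/49}$.
* Pokrovskiy, Versteegen and Williams [8] proved the conjecture for large trees whose maximum degree is bounded by a constant.
* For arbitrary trees and hosts, it suffices that $\delta(G)\ge(1-\gamma)m$ and $\Delta(G)\ge m$, for a tiny constant $\gamma>0$ [4]. It also suffices that $\delta(G)\ge\lfloor 2m/3\rfloor$ and $\Delta(G)$ exceeds a very large function of $m$ [4]. Hyde and Reed [6] lowered the minimum degree in the last statement to $m/2$.

Two recent related results do not apply here. The Erdős–Sós theorem, whose proof was found by GPT-6 Astra (see [11]), needs average degree about $m$. The theorem of Davoodi, Piguet, Řada and Sanhueza-Matamala [3] needs a dense host with linearly many vertices of degree above $m$.

We prove the asymptotic form of the conjecture in full.

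**Theorem 1.1.** *For every $\alpha>0$ there is $m_0$ such that, for all $m\ge m_0$, every graph $G$ with $\delta(G)\ge(\frac23+\alpha)m$ and $\Delta(G)\ge(1+\alpha)m$ contains every tree with $m$ edges.*

Applying this with $\alpha=\delta/2$ and with $\lfloor(1-\delta)m\rfloor$ in place of $m$ gives the following.

**Corollary 1.2.** *For every $\delta\in(0,1)$ and all sufficiently large $m$, every graph with minimum degree at least $\lfloor 2m/3\rfloor$ and maximum degree at least $m$ contains every tree with at most $(1-\delta)m$ edges.*

This is the main theorem of [9] with the hypothesis $|V(G)|=m+1$ removed. It also removes both restrictions from the result of [2]. The constants $\frac23$ and $1$ are best possible [4]. We do not prove the exact conjecture, and Theorem 1.1 does not imply the exact special cases in [8, 10].

**Method.** Section 2 solves a fractional embedding problem by linear programming duality. Section 3 gives tools for sparse hosts. Section 4 replaces an arbitrary host by a model to which the fractional theorem applies, and Section 5 turns the fractional solution into an embedding.

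Several ingredients come from earlier work. Cutting a tree into seeds and shrubs goes back to [1, 5], and the sets $U^+$ in Section 3 are a variant of the shadows of [5]. Splitting a tree between two regions, and balancing its colour classes, are used in [2, 4]. Choosing a seed's image to see half of a given set is an idea from [9]. A different fractional relaxation is used in [3].

## 2. The fractional theorem

### 2.1 Statement

Fix $\varepsilon>0$ and $m$. The *measure* of a vertex set $X$ is $\|X\|=|X|/m$. A *host* is a finite graph $H$ with $\|N(v)\|>\frac23$ for all $v$, together with a set $P\subseteq V(H)$ with $\|P\|\ge1+\varepsilon$. We add a vertex $w\notin V(H)$ with $N(w)=P$. Neighbourhoods of all other vertices are taken in $H$. The *distance* of a vertex is its distance from $P$, and $w$ has distance $0$.

A *weighted tree* consists of a tree $K$, whose vertices are called *seeds*, and finitely many rooted trees, called *shrubs*. Each shrub has a positive weight and is carried by one seed. We may always split a shrub into copies that share its weight.

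The root of a shrub has depth $1$. Let $o$ and $e$ be its numbers of vertices of odd and even depth. A shrub is *trivial* if it has one vertex; otherwise $e\ge1$. For a family of shrubs, $o$ and $e$ denote weighted sums, the *mass* is $o+e$, and the *count* is the sum of the weights. Applied to a seed or a set of seeds, these terms refer to the shrubs carried. The total mass is required to be $1$.

We write $A,B$ for the colour classes of $K$, in either order. The colouring extends to the shrubs, where each root is regarded as adjacent to its seed. The two colours have masses $e(A)+o(B)$ and $o(A)+e(B)$. The *branches* at a seed $c$ are the components of $K-c$, with their shrubs. A *centroid* is a seed whose branches all have mass at most $\frac12$; one always exists.

A *placement* is a homomorphism $\varphi:K\to H+w$ sending at most one seed to $w$. The images of seeds are *positions*. When a seed $c$ has been placed, putting a branch at $c$ *on the edge $(x,r)$* means mapping it alternately to $x$ and $r$, with the neighbour of $c$ at $x$.

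A *route* for a shrub at position $z$ is a walk $zv_1v_2v_3$ with all $v_i\in V(H)$. It sends the root to $v_1$, the even vertices to $v_2$, and the remaining odd vertices to $v_3$. A *routing* chooses a route for every shrub, after splitting. The *load* of $v$ is the total weight of the shrub vertices sent to $v$. A placement is *feasible* if some routing has all loads at most $1/m$.

**Theorem 2.1.** *In every host, every weighted tree has a feasible placement with at most $2/\varepsilon+5$ positions, all of distance at most $8$.*

Two vertices $u,v$ of $H$, possibly equal, are *close* if $\|N(u)\cup N(v)\|\le1$, and *far* otherwise. Close vertices have a common neighbourhood of measure greater than $\frac13$, and each is adjacent to more than half of the neighbours of the other.

### 2.2 Valuations

Suppose a placement is infeasible. The load vectors of routings form a polytope. By separation there are prices $p(v)\ge0$ such that every routing satisfies
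$$\sum_v \operatorname{load}(v)p(v)>\frac1m\sum_v p(v).$$
List the vertices by decreasing price. For $0\le t\le1$, let $X_t$ consist of the first $\lfloor tm\rfloor$ vertices, and let $u_t$ be the next one. Define
$$\operatorname{val}(v)=p(u_{2/3})-p(v),\qquad g(t)=\operatorname{val}(u_t),\qquad D=\int_0^1g .$$
We call this a *valuation* of the placement. The *value* of a system of loads is $\sum_v\operatorname{load}(v)\operatorname{val}(v)$. The following facts are immediate.

* Every routing has value less than $D$. Any loads that sum to $1$ and are at most $1/m$ have value at least $D$.
* The step function $g$ is nondecreasing, and $g(\frac23)=0$.
* Every vertex outside $X_t$ has value at least $g(t)$. Every set of measure greater than $t$ contains such a vertex.

In particular, every vertex has a neighbour of nonnegative value. Whenever we leave a route or some of its steps unspecified, we use such neighbours. Thus every shrub can be routed with nonnegative value, and $D>0$.

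Since $g\le0$ on $[\frac13,\frac23]$,
$$D\le\int_0^{1/3}\bigl(g(j)+g(1-j)\bigr)\,dj .$$
Scale the prices so that the maximum of this integrand is $1$, attained at $j_0$, say. Put $h=-g(\frac13)\ge0$. Then
$$D\le\tfrac13,\qquad g(1)-h\ge1,\qquad D\le\tfrac13-\beta+\beta\bigl(g(\tfrac23+\beta)-h\bigr)\quad(0\le\beta\le\tfrac13).\tag{1}$$
Also, for every $k\in(0,\frac13]$ there is $j\in[0,k]$ with
$$k\,g(j)+\tfrac13\,g\bigl(1-\tfrac{j}{3k}\bigr)\ge D,\tag{2}$$
because the average of the left side over $j\in[0,k]$ is $\int_0^kg+\int_{2/3}^1g$.

The *standard pair* of the valuation is $(S,X)=(X_{j_0},X_{1-j_0})$. It satisfies
$$S\subseteq X,\qquad\|S\|\le\tfrac13,\qquad\|S\|+\|X\|\le1.\tag{3}$$
For any pair satisfying (3), put $I(X)=\{v\in V(H):N(v)\subseteq X\}$. Any two vertices of $I(X)$ are close. Call a vertex $z$

* *odd-good* if $N(z)\not\subseteq X$;
* *even-good* if $N(z)\setminus S\not\subseteq I(X)$.

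The vertex $w$ is always odd-good.

For the standard pair, **a shrub at an odd-good position can be routed with value at least $o$, and one at an even-good position with value at least $e$**, per unit weight. In the first case take $v_1=v_3\notin X$. In the second, for a nontrivial shrub, take $v_1\notin S$ and $v_2\notin X$. This gives at least $g(j_0)+e(1-g(j_0))\ge e$.

### 2.3 Five lemmas

**Lemma 2.2.** *Suppose $e(A)\ge\frac13$. Let $0\le j\le\frac13$, and let $Y\subseteq P$ satisfy $\|Y\|\ge1+\varepsilon-j$ and $\|N(Y)\|\le1-j$. Place $A$ at any $y\in Y\setminus N(Y)$ and $B$ at any neighbour of $y$. In any valuation of this placement, the shrubs of $A$ can be routed with value at least $\min\{D,\,D+o(A)-j\}$.*

*Proof.* Let $a\in Y$ have maximum value, so $\operatorname{val}(a)\ge g(1-j)\ge0$. The set $N(a)\cap N(y)$ has measure greater than $\frac13$ and is disjoint from $Y$. Let $v$ have maximum value in it. Then $\operatorname{val}(v)\ge-h$. The two sets together have measure greater than $1$, so $a$ or $v$ has value at least $g(1)$.

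If $a$ does, route the nontrivial shrubs through $v_1=v$, $v_2=a$. This gives at least $e(A)(g(1)-h)\ge D$. If $v$ does, use the route $yvav$. This gives at least $o(A)+\frac13g(1-j)$, which is at least $o(A)+D-j$ by (1) with $\beta=\frac13-j$. ∎

Call a seed $t$ *large* if $\max\{o(t),e(t)\}\ge\frac13$.

**Lemma 2.3.** *If $t$ is large, then one of the following holds.*

*(a) There is a feasible placement with $t$ at $w$ and all branches on one edge.*

*(b) There is $Y\subseteq P$ with $\|N(Y)\|\le1$ and $\|Y\setminus N(Y)\|\ge\varepsilon$ such that placing the class of $t$ at any $y\in Y\setminus N(Y)$, and the other class at a neighbour of $y$, is feasible.*

*Proof.* Suppose a placement as in (a) is infeasible, and take a valuation. Since $w$ is odd-good, $o(t)<\frac13\le e(t)$. Let $k\le o(t)$ be the count of $t$, and take $j$ from (2). By (2), $w$ is not even-good for the pair $(X_j,X_{1-j/(3k)})$. Hence $Y=P\setminus X_j$ satisfies $\|N(Y)\|\le1-j$. Since $j\le o(t)$, Lemma 2.2 gives (b). ∎

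**Lemma 2.4.** *Suppose no seed is large. Let $V_1,\Sigma,V_2$ partition $V(H)$, with $\|\Sigma\|\le\frac13$ and no edges between $V_1$ and $V_2$. Let $z\in\Sigma\cup\{w\}$ have neighbours in both $V_1$ and $V_2$. Then there is a feasible placement with a centroid at $z$ and all branches on two edges, one inside $V_1$ and one inside $V_2$.*

*Proof.* Let $c$ be a centroid, let $k\le o(c)<\frac13$ be its count, and put $Z_i=N(z)\cap V_i$. Then $\|Z_1\|+\|Z_2\|>\frac13$.

We first divide the branches at $c$ and the shrubs of $c$ into two groups. Group $i$ will have mass at least $\frac13$, and its shrubs at $c$ will have count $k_i\le\|Z_i\|$.

Say $\|Z_2\|>\frac16$. Put the largest shrubs of $c$, up to count $k_2=\min\{k,\|Z_2\|\}$, in group 2, and the others in group 1. If group 2 now has mass at least $\frac13$, put all branches in group 1. This works because $c$ has mass less than $\frac23$.

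Otherwise group 1 has mass less than $\frac16$. Indeed, if it is nonempty then $k_2>\frac16$, so group 2 contains a trivial shrub, and all shrubs in group 1 are trivial. Add branches to group 1 in decreasing order of mass until its mass reaches $\frac13$. Its mass is then at most $\frac23$. Put the remaining branches in group 2.

Place $c$ at $z$ and the branches of group $i$ on an edge inside $V_i$ starting in $Z_i$. Suppose this is infeasible, and take a valuation. From here on the roles of the two groups are symmetric. Let
$$b=\min_{v\in V_1\cup V_2}\ \max_{u\in N(v)}\operatorname{val}(u),$$
and assume the minimum is attained at $v^*\in V_1$. Call all shrub vertices *movable*, except the roots of the shrubs of $c$. The movable vertices have mass at least $\frac23$.

*Every shrub can be routed with value at least $b-h$ times half its number of movable vertices.* To see this, assume $b>h$, and note that each vertex of $V_i$ has a neighbour in $V_i$ of value at least $-h$. For a shrub not at $c$, we can send its odd vertices to value at least $b$. Alternatively, we can send its root to such a neighbour and its even vertices to value at least $b$. For a nontrivial shrub at $c$, send the root to a vertex of $Z_1\cup Z_2$ of value at least $-h$. If $e\ge o-1$, send the even vertices to value at least $b$. Otherwise send them to a vertex of $V_1\cup V_2$ of value at least $-h$, and send the other $o-1\ge e+1$ vertices to value at least $b$. This proves the assertion.

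It follows from (1) that $b<g(1)$. For $v\in V_2$, the set $N(v^*)\cup(N(v)\cap V_2)$ has measure greater than $1$. So $v$ has a neighbour in $V_2$ of value at least $g(1)$.

Let $\zeta$ be the maximum value in $Z_2$, and let $n\ge\frac13-k_2$ be the movable mass of group 2. We can send the roots at $c$ in group 2 to value $\zeta$, and all movable vertices of group 2 to value at least $g(1)$. Put $g^*=g(\frac23+k_2)$. Considering $N(v^*)\cup Z_2$ shows that $\max\{b,\zeta\}\ge g^*$. Moreover,
$$D\le\int_0^{1/3}g+k_2g^*+(\tfrac13-k_2)g(1).\tag{4}$$
If $\zeta\ge g^*$, group 2 alone achieves value $D$. Hence $b\ge g^*$.

Put $x=\max\{0,\frac13-n\}\le k_2$. Group 1 has movable mass at least $2x$, so it can achieve value $x(g^*-h)$. Reroute the trivial shrubs of $c$ in group 2 with nonnegative value. The nontrivial ones have count $k'\le\min\{n,k_2\}$, so $k'+x\le\frac13$. Since $\|Z_2\|\ge k'$, we have $k'\zeta\ge\int_0^{k'}g$. Also $-xh\ge\int_{k'}^{1/3}g$. The total value is therefore at least
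$$\int_0^{1/3}g+xg^*+(\tfrac13-x)g(1),$$
which is at least $D$ by (4). This is a contradiction. ∎

**Lemma 2.5.** *Suppose no seed is large. There is a seed $c$ with the following property. Regard each branch at $c$ as one piece, and all shrubs of $c$ as one further piece. The pieces can be divided into two groups so that, if $a_i,b_i$ are the masses of the two colours in group $i$, then $a_1+b_2$ and $a_2+b_1$ lie in $[\frac13,\frac23]$.*

*Proof.* The *excess* of a piece is its mass in the first colour minus its mass in the second. Assume the total excess $F$ is nonnegative, and put $\ell=F/2-\frac16\le\frac13$. We need group 1 to have excess in $[\ell,\ell+\frac13]$. If $\ell\le0$, let it be empty.

Otherwise root $K$, and let $c$ be a lowest seed whose subtree has excess at least $\ell$. Each child branch has excess less than $\frac13$, as does the piece formed by the shrubs of $c$. Add these pieces to group 1 until its excess first reaches $\ell$. ∎

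**Lemma 2.6.** *Suppose $x\in P$ is close to every vertex of $P$. Suppose $P$ already carries loads, each at most $1/m$, with total at most $1-o(B)$. Then there is a placement with $A$ at $x$ and $B$ in $N(x)\cup\{w\}$, using at most $2/\varepsilon+3$ positions, with the following property. Each $s\in B$ can distribute an additional load $o(s)$ over $N(\varphi(s))\cap P$ so that all loads remain at most $1/m$.*

*Proof.* Assume $B\neq\emptyset$, and let $t\in B$ maximise $o(t)$. Start with the other seeds of $B$ as singleton bundles, and merge two bundles whenever their combined $o$ is at most $\varepsilon$. At most $2/\varepsilon+1$ bundles remain, each with $o\le\max\{o(t),\varepsilon\}$.

Treat the bundles in turn. When a bundle with $o=\ell$ is reached, the unused capacity of $P$ is at least $\varepsilon+o(t)+\ell\ge2\ell$. Each vertex of $P$ is adjacent to more than half of $N(x)$, so some $r\in N(x)$ sees at least half of this capacity. Place the bundle at $r$. Finally place $t$ at $w$. ∎

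### 2.4 Proof of Theorem 2.1

**Reductions.** By Lemma 2.3 we may assume that no seed is large. We may then assume that the host has no partition as in Lemma 2.4 with $z$ of distance at most $6$. In particular, $P$ lies in one component of $H$. Furthermore:

$(*)$ *For every pair satisfying (3), every vertex of distance at most $6$ is odd-good or even-good.*

Indeed, suppose $v$ is neither. Put $V_1=V(H)\setminus X$, $V_2=X\cap I(X)$ and $\Sigma=X\setminus V_2$. Since $V_2\supseteq N(v)\setminus S$, we have $\|\Sigma\|<\frac13$. The set $V_1$ meets $P$, and every vertex of $\Sigma$ has a neighbour in $V_1$. If $P$ meets $V_2$, take $z=w$. Otherwise let $z$ be the penultimate vertex of a shortest path from $P$ to $V_2$. Either choice contradicts our assumption.

We are in *Case I* if some edge with far ends has an end of distance at most $5$, and in *Case II* otherwise. Call a placement *admissible* if it has at most $2/\varepsilon+5$ positions, all of distance at most $6$ in Case I and at most $4$ in Case II.

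In Case I, delete all shrubs with $\min\{o,e\}\ge(o+e)/3$. In Case II, delete all nontrivial shrubs. We claim that, in any valuation of an admissible placement, each deleted shrub can be routed with value at least $(o+e)/3$. In Case I this follows from $(*)$.

In Case II, every vertex $z\ne w$ of distance at most $5$ is even-good for the standard pair. By $(*)$ we may assume $z$ has a neighbour $y\notin X$. Then $z$ and $y$ are close, so they have a common neighbour outside $S$, as required.

The vertex $w$ is also even-good. Otherwise $Y=P\setminus S\subseteq I(X)$. Choose $y\in P\setminus X$. Then $N(y)$ is disjoint from $Y$, and every vertex of $Y$ is close to $y$. So some $r\in N(y)$ satisfies $\|N(r)\cap Y\|>\|Y\|/2>\frac13$. Then $y$ and $r$ are far, contrary to Case II.

This proves the claim for shrubs with $o\le2e$. If $o>2e\geq 2$, choose $v_1$ of nonnegative value. As $v_1$ is even-good, we can choose $v_2\notin S$ and $v_3\notin X$. The value is at least $o-1\ge(o+e)/3$. The claim follows.

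If no shrubs remain, we are done. Otherwise rescale the remaining shrubs to mass $1$. An admissible placement that is feasible for them is feasible for the original tree: in any valuation, both the deleted and the remaining shrubs could achieve $D$ times their mass.

We now work with the rescaled tree and suppose that all admissible placements are infeasible. By Lemma 2.3, again no seed is large.

**Step 1: both $e(A)$ and $e(B)$ are less than $\frac13$.**

Suppose $e(A)\ge\frac13$. Let $k$ be the count of all nontrivial shrubs, and put $\sigma=\min\{k,\frac19\}$. For an admissible placement, take a valuation and apply (2) with $\sigma$. Call the resulting pair $(S,X)=(X_j,X_{1-j/(3\sigma)})$ an *obstruction*. It satisfies
$$\|S\|\le j\le\sigma,\qquad\|X\|\le1-3j.$$

Credit each seed $s$ with $o(s)$ if its position is odd-good for this pair, or with $e(s)$ if it is even-good, choosing freely if both hold. *The total credit is less than $\frac13$.*

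If $k\le\frac19$, this follows directly from (2). Otherwise (2) reads $g(1-3j)+\frac13g(j)\ge3D$. So a shrub at an odd-good position can achieve $3Do$, and a shrub with $e\ge3$ at an even-good position can achieve $3De$. An undeleted shrub with $e\le2$ has $e<o$, so by $(*)$ for the standard pair it can achieve $e\ge3De$. Thus credit $\frac13$ would give value $D$.

The vertex $w$ is even-good for every obstruction. Otherwise apply Lemma 2.2 to $Y=P\setminus S$. In a valuation of the resulting placement, each nontrivial shrub of $B$ can achieve value at least $1$, by $(*)$. Since $o(A)$ is at least the count of $A$, and $j\le k$, the total value would reach $D$.

For each $z\in V(H)$ of distance at most $2$, place $A$ at $z$ and $B$ at a neighbour. Let $(S(z),X(z))$ be an obstruction, with parameter $j(z)$. Then $z$ is not even-good for it. Thus $Y(z)=N(z)\setminus S(z)$ has measure greater than $\frac59$ and satisfies $N(Y(z))\subseteq X(z)$. Consequently,
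$$\|N(u)\cap N(z)\|\le\tfrac19\text{ for }u\notin X(z);\quad\text{in particular, }X(z)\text{ contains all vertices close to }z.\tag{5}$$

We next show that
$$\|N(z)\cup N(r)\|>\tfrac{10}9\qquad(z\in P,\ r\in Y(z)).\tag{6}$$
By $(*)$ there is $y\in Y(z)\setminus X(z)$. Its neighbourhood lies in $X(z)\setminus Y(z)$. Hence $\|X(z)\cap Y(z)\|<\frac13-3j(z)$, and so $\|Y(z)\setminus X(z)\|>\frac13$. All of $Y(z)$ is close to $r$ and therefore lies in $X(r)$. If some $a$ belonged to $Y(z)\cap Y(r)$, then $X(r)$ would also contain $N(a)\subseteq X(z)$, giving $\|X(r)\|>1$. So $N(z)\cap N(r)\subseteq S(z)\cup S(r)$, which proves (6).

Choose $x_1\in P$, $x_2\in P\setminus X(x_1)$ and $r_1\in Y(x_1)$. The sets $Y(x_1)\subseteq X(r_1)$ and $Y(x_2)$ are disjoint, so we can choose $r_2\in Y(x_2)\setminus X(r_1)$. By (5),
$$\|N(x_1)\cup N(x_2)\|>\tfrac{11}9,\qquad\|N(r_1)\cup N(r_2)\|>\tfrac{11}9.\tag{7}$$
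Also $N(r_i)\subseteq X(x_i)$ and $Y(x_i)\subseteq X(r_i)$.

Take $c$ and the groups from Lemma 2.5. Place $c$ at $w$ and the branches of group $i$ on $(x_i,r_i)$. Let $(S,X)$ be an obstruction. Say that an ordered edge $(p,q)$ *succeeds* if $p$ is odd-good and $q$ is even-good. By (5), if $I(X)$ contains a vertex of distance at most $2$, then $\|I(X)\|\le1$.

Each edge $x_ir_i$ succeeds in some direction. Its ends are far, so one of them is odd-good. One of them is even-good, since otherwise (6) gives $\|I(X)\|>1$. By $(*)$, each end is good in at least one sense, and the assertion follows.

In each direction, at least one of the two edges succeeds. To see this, let $(p_i,q_i)=(x_i,r_i)$ for both $i$, or $(r_i,x_i)$ for both $i$. If neither succeeds, then for each $i$ either $p_i\in I(X)$ or $N(q_i)\setminus S\subseteq I(X)$. By (7), neither alternative can hold for both indices. So, say, $p_1\in I(X)$ and $N(q_2)\setminus S\subseteq I(X)$. Then $X(p_1)$ contains all of $N(q_1)\cup N(q_2)$ except a set of measure at most $\frac29$. This contradicts (7).

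Hence the two edges succeed in opposite directions. We can therefore credit one entire colour in group 1 and the other in group 2. This includes the shrubs of $c$, because $w$ is good in both senses. By Lemma 2.5 the credit is at least $\frac13$, a contradiction.

A *far triple* $(x,z,x')$ consists of a vertex $z\in V(H)$ of distance at most $3$ and far vertices $x,x'\in N(z)$. Given one, every set $Z$ with $\|Z\|>\frac23$ satisfies
$$\|Z\cup N(x)\|+\|Z\cup N(x')\|\ge\|N(x)\cup N(x')\|+\|Z\|>\tfrac53.$$
So there are $\beta,\beta'\ge0$ with
$$\beta+\beta'=\tfrac13,\qquad\|Z\cup N(x)\|>\tfrac23+\beta,\qquad\|Z\cup N(x')\|>\tfrac23+\beta'.\tag{8}$$

**Step 2: if there is a far triple, then $o(A),o(B)>\frac13$.**

Suppose $o(A)\le\frac13$. Let $a^-\le a^+\le\frac13$ be the numbers $o(A),e(A)$ in increasing order. Then $o(B)+a^-=1-a^+-e(B)>\frac13$.

Consider placements with $A$ at $z$ and $B$ in $\{x,x'\}$. Fix a valuation and its standard pair for each. At most one of $x,x'$ lies in $I(X)$. Some position of a seed of $B$ lies in $I(X)$, since otherwise we achieve $o(B)+a^-$.

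Move the seeds of $B$ one at a time from $x'$ to $x$. We find two placements differing only at one seed $s$, such that in each of them the position of $s$ lies in the respective set $I(X)$.

In each placement, the seeds of $B$ at that position can achieve $e$, by $(*)$. The other seeds of $B$ can achieve $o$, and $A$ can achieve $a^-$. Let $\theta$ and $\theta'$ be the resulting totals when $s$ is at $x$ and $x'$, respectively. Put $F=a^+-a^-$, $f=o(s)-e(s)$ and $d=\min\{F,f\}$. Then $\theta+\theta'=1-F-f$. As $F,f\le\frac13$,
$$(\tfrac13-\theta)+(\tfrac13-\theta')\le d.$$

If $o(A)\ge e(A)$, put $Z=N(z)$. Otherwise choose $v\in N(z)$ outside the sets $X_{1/3}$ of both valuations, and put $Z=N(v)$. Take $\beta,\beta'$ from (8). By symmetry assume $\frac13-\theta\le3\beta d$, and work in the placement with $s$ at $x$.

Put $u=\min\{1,g(\frac23+\beta)-h\}$. By (1), $D\le\frac13-\beta(1-u)$. Some $y\in Z\cup N(x)$ has value at least $u+h$.

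* If $y\in N(x)$, the shrubs of $s$ can achieve $o(s)u$ instead of $e(s)$.
* If $y\in Z$, the shrubs of $A$ can achieve $a^+u$ instead of $a^-$. Send their odd vertices to $y$ when $o(A)\ge e(A)$, and use $v_1=v$, $v_2=y$ for the nontrivial shrubs otherwise.

In either case the change is at least $d-(1-u)/3$. Making this change for a fraction $3\beta$ of each shrub concerned gives total value at least
$$\theta+3\beta d-\beta(1-u)\ge D,$$
a contradiction.

**Step 3: there is no far triple.**

Suppose there is one, so $o(A),o(B)>\frac13$. In Case I, place $A$ and $B$ on an edge with far ends. One end is odd-good, giving value greater than $\frac13$. So we are in Case II, and all shrubs are trivial. By Hall's theorem, a placement is feasible if the mass at every set $\Pi$ of positions is at most $\|N(\Pi)\|$.

Assume $\frac12\le o(B)<\frac23$, and let $t\in B$ maximise $o(t)$. If $o(t)\le\frac16$, apply (8) with $Z=N(z)$. Choose a subset of $B$ with mass in $[\beta,\beta+\frac16]$ and place it at $x$. The rest of $B$ has mass at least $\beta'$; place it at $x'$. With $A$ at $z$, Hall's condition follows from (8).

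Hence $o(t)>\frac16$. For $y\in P$ and $r\in N(y)$, place $t$ at $w$, $A$ at $y$, and the rest of $B$ at $r$. Failure of Hall's condition gives
$$\|N(y)\cup N(r)\|<\tfrac56.\tag{9}$$

If all vertices of $P$ are pairwise close, spread the load $o(A)$ evenly over the neighbourhood of one of them and apply Lemma 2.6. Otherwise take far $y_1,y_2\in P$ and any $r_i\in N(y_i)$. By (9), $N(y_1)$ and $N(y_2)$ are disjoint, and $\|N(r_i)\cap N(y_i)\|>\frac12$. So each of $y_1,r_1$ is far from each of $y_2,r_2$.

Place a centroid at $w$. Divide its branches into two groups of mass at most $\frac23$, and put group $i$ on $(y_i,r_i)$. Hall's condition holds, a contradiction.

**Step 4: conclusion.**

Let $H_0$ be the component containing $P$. We claim that the ends of every even walk $u_0u_1\cdots$ in $H_0$ are close.

First let $u_0\in P$. By Step 3, $u_0$ is close to itself. If $u_0$ is close to $u_i$, then $u_{i+1}$ has distance at most $3$, so $u_i$ is close to $u_{i+2}$. Now $u_0$ and $u_{i+2}$ each see more than half of $N(u_i)$. They have a common neighbour, so they are close by Step 3. This induction also shows that every vertex of $H_0$ has distance at most $3$. The same argument therefore works from every starting vertex.

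If $H_0$ is not bipartite, all its vertices are pairwise close. Then Case II holds and all shrubs are trivial. Choose $A$ with $o(A)\le\frac12$ and apply Lemma 2.6 as in Step 3.

So $H_0$ is bipartite, with sides $U_1,U_2$, where $\|P\cap U_1\|>\frac12$. If each side is to receive total load at most $\frac23$, every neighbourhood always contains an unsaturated vertex. We can then route greedily, each time sending as much of a shrub as possible along a route through unsaturated vertices.

Suppose $P$ meets $U_2$. Apply Lemma 2.5, numbering the groups so that the shrubs of $c$ are in group 1. Place $c$ at $w$ and the branches of group $i$ on an edge starting in $P\cap U_i$. Route the shrubs of $c$ first, with their roots in $P\cap U_1$, which is possible as $o(c)<\frac13$. Each side receives load at most $\frac23$, so the greedy routing succeeds.

Finally suppose $P\subseteq U_1$. If both colours have mass at most $\frac23$, placing $K$ on any edge at $P$ works. Otherwise name the classes so that $o(A)+e(B)<\frac13$. Spread the load $e(A)$ evenly over $P$ and apply Lemma 2.6 with any $x\in P$. This assigns to $P$ the even vertices of the shrubs of $A$ and the odd vertices of the shrubs of $B$.

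For the portion of a shrub assigned to $y\in P$, spread its other colour evenly over $N(x)\cap N(y)$. That set has measure greater than $\frac13$, so all loads on $U_2$ are at most $3(o(A)+e(B))/m<1/m$. This final contradiction proves Theorem 2.1. ∎

## 3. Tools for sparse hosts

Suppose Theorem 1.1 is false. Then there are $0<\varepsilon<10^{-3}$ and a sequence of pairs $(G,T)$ such that $T$ is a tree with $m$ *vertices*, $m\to\infty$, and
$$\delta(G)\ge(\tfrac23+100\varepsilon)m,\qquad\Delta(G)\ge(1+100\varepsilon)m,\qquad T\not\subseteq G.$$

Fix a nonprincipal ultrafilter on the index set. Limits and asymptotic notation refer to this ultrafilter, and assertions are meant for a set of indices belonging to it. A vertex set (that is, a sequence of sets) is *bounded* if it has size $O(m)$. Otherwise its size divided by $m$ tends to infinity.

A statement proved for every bounded $U$ holds uniformly over all $U$ with $|U|\le bm$, for each fixed $b$. To see this, apply it to a worst such $U$ at each index.

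**Lemma 3.1.** *Let $0<\lambda\le1$. Write $U^+$ for the union of $U$ and the set of vertices with fewer than $(\lambda+\varepsilon)m$ neighbours outside $U$. Suppose $U^+$ is bounded whenever $U$ is. Then every bounded $U$ has a bounded superset $U^*$ with the following property. For every rooted forest with at most $\lambda m$ vertices, every injection of its roots into $V(G)\setminus U^*$ extends to an embedding in $G-U$.*

*Proof.* Put $U_0=U$ and $U_{i+1}=U_i^+$. Choose a constant $b\ge1$ with $|U_1|\le bm$.

*Paths.* Let $U'=U_{\lceil b/\varepsilon^2\rceil+1}$. We claim that if $v\notin U'\cup F$ and $|F|+\ell\le\lambda m$, then $G-U-F$ has a path with $\ell$ edges starting at $v$.

Otherwise a depth-first search tree of the component of $v$, rooted at $v$, has height less than $\ell$. Every edge of the component joins an ancestor to a descendant. So each vertex of this tree outside $U_{i+1}$ has at least $\varepsilon m$ proper descendants outside $U_i$.

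In particular, the lowest vertices outside $U_1$ have disjoint sets of at least $\varepsilon m$ descendants in $U_1$. Hence all vertices of the tree outside $U_1$ lie on at most $b/\varepsilon$ paths from the root. For $i\ge1$, a vertex outside $U_{i+1}$ therefore has a descendant outside $U_i$ at least $\varepsilon^2m/b$ levels lower. Iterating from $v$ gives height at least $m$, a contradiction.

*Small trees.* Let $\eta=\varepsilon^2/(5b)$ and $|F|\le\lambda m$. Repeatedly delete vertices of degree less than $\eta m$ from $G-U-F$. Let $Y$ be the set of deleted vertices outside $U_1$. Counting edges at $Y$ gives
$$\varepsilon m|Y|/2\le\eta m(bm+|Y|),$$
so $|Y|<\varepsilon m$. Every $v\notin U_2$ has at least $\varepsilon m$ neighbours outside $U_1\cup F$, and one of them survives. Thus any rooted tree with at most $\eta m$ vertices can be attached to $v$ greedily, avoiding $U\cup F$.

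*The forest.* The vertices whose subtrees have more than $\eta m$ vertices are covered by at most $n=\lceil1/\eta\rceil$ paths from the roots. Put $W_0=U_2$, $W_{i+1}=W_i'$ and $U^*=W_n$. Add the paths one at a time, with the new part of the $i$th avoiding $W_{n-i}$ and all earlier images. All embedded vertices then lie outside $U_2$, and we attach the remaining small trees one at a time. ∎

**Lemma 3.2.** $\Delta(G)=O(m)$.

*Proof.* Suppose not. Let $\theta$ be the supremum of the numbers $t\in[0,1]$ for which there is a bounded $U$ such that the set of vertices with at least $tm$ neighbours in $U$ is unbounded. Put $\tau=\min\{\frac12,\max\{0,\theta-3\varepsilon\}\}$.

If $\tau>0$, there is a nonempty bipartite subgraph with sides $Y,Z$ such that $Z$ is bounded, degrees in $Y$ are at least $(\tau+\varepsilon)m$, and degrees in $Z$ are at least $\omega m$, where $\omega\to\infty$. To find it, take a bounded $U$ and a disjoint unbounded set $Y_0$ of vertices with at least $(\tau+2\varepsilon)m$ neighbours in $U$. Put $\omega=\varepsilon|Y_0|/(2|U|)$, and repeatedly delete vertices violating the degree bounds. Deletions in $U$ destroy at most $\omega m|U|$ edges, so at most half of $Y_0$ is deleted.

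If $\tau=0$, let $Z$ consist of one vertex of maximum degree. If $\tau=\frac12$, then $T$ embeds greedily with its smaller colour class in $Z$. So assume $\tau<\frac12$. By the definition of $\theta$, Lemma 3.1 applies with $\lambda=\frac23-\tau+\varepsilon$.

We choose a subtree $T_1$ and a *marked* colour class of $T_1$ with at most $\tau m+3$ vertices.

* If $\tau\ge\frac13$, take any subtree with $\lfloor2\tau m\rfloor$ vertices and mark its smaller class. Fewer than $\lambda m-1$ vertices remain.
* If $\tau<\frac13$, take a vertex $c$ such that all components of $T-c$ have at most $m/2$ vertices. At most two have more than $(\frac23-\tau)m$ vertices. Starting from $c$, grow $T_1$ into each of these until at most $(\frac23-\tau)m$ of its vertices remain. Each contributes at most $(\tau-\frac16)m+1$ vertices, so $|T_1|\le\tau m+3$. Mark the class of $c$. When $\tau=0$, we have $T_1=\{c\}$.

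In both cases, every component of $T-T_1$ has at most $\lambda m$ vertices. At most $\lambda m-1$ vertices of $T-T_1$ hang from any one unmarked vertex.

Embed $T_1$ greedily, starting at a marked vertex, with marked vertices in $Z$ and unmarked vertices in $Y$. Let $U$ always denote the union of $Z$ and the images used so far. Choose the image of each unmarked vertex outside $U^*$, and immediately embed the part of $T-T_1$ hanging from it, using Lemma 3.1. Finally embed the components hanging from marked vertices one at a time, each rooted at a neighbour outside the current $U^*$. These choices are possible because the degrees in $Z$ are not $O(m)$. Thus $T\subseteq G$, a contradiction. ∎

Let $w$ be a vertex of maximum degree. Put each other vertex into a set $R$ independently with probability $2\varepsilon$. By Lemma 3.2, Chernoff's bound and the Lovász local lemma, we can ensure that every vertex $v$ has between $\varepsilon m$ and $3\varepsilon\deg(v)$ neighbours in $R$. Any embedding in $G-R$ of a subtree of $T$ with at least $(1-\varepsilon)m$ vertices then extends greedily to $T$, using $R$.

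Replace $G$ by $G-R$. Now $\delta(G)\ge(\frac23+90\varepsilon)m$ and $\deg(w)\ge(1+90\varepsilon)m$. **It suffices to embed a subtree of $T$ with at least $(1-\varepsilon)m$ vertices.**

Since $\Delta(G)=O(m)$, only $O(m)$ vertices have $\varepsilon m$ neighbours in a given bounded set. So Lemma 3.1 applies with $\lambda=\frac23+10\varepsilon$. From now on $U^*$ refers to this value of $\lambda$.

## 4. Passing to the fractional problem

### 4.1 Cutting the tree

Root $T$ arbitrarily. Repeatedly select a lowest vertex whose remaining subtree has more than $\sqrt m$ vertices, and cut off that subtree. This gives a set $W$ of $O(\sqrt m)$ vertices such that all components of $T-W$ have at most $\sqrt m$ vertices. Add to $W$ the branching vertices of the minimal subtree containing $W$. That subtree now consists of $O(\sqrt m)$ paths $u_0\cdots u_\ell$ between consecutive vertices of $W$.

Declare the vertices of $W$ to be seeds, and put $\Lambda=\lceil\log m\rceil$. On a path with $\ell\le2\Lambda+10$, declare all vertices to be seeds.

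On a longer path, consider the $\Lambda$ largest integers $i$ with $2i+2<\ell$. Choose one for which the fewest vertices hang off the path at $u_{2i}$ and $u_{2i+1}$, and delete those hanging vertices. Call $u_{2i}u_{2i+1}$ a *bridge*, and declare $u_1$ and $u_{2i+2},\dots,u_{\ell-1}$ to be seeds. The path $u_2\cdots u_{2i-1}$, with everything hanging from it, is a *link shrub*, rooted at $u_2$ and carried by $s=u_1$. It *leads to* the seed $s'=u_{2i+2}$, which has odd distance from $s$.

The remaining components outside the seeds are *end shrubs*. Each is attached at its root to a single seed, which carries it. Let $K$ be the tree on the seeds formed by the edges of $T$ between seeds and an edge $ss'$ for each link shrub.

We have deleted at most $m/\Lambda=o(m)$ vertices. Seeds and bridges contain $o(m)$ vertices, and each shrub has at most $\sqrt m$. Each seed carries at most one link shrub and is adjacent to at most one bridge.

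Order the seeds by decreasing total size of their end shrubs. Let $a_i$ be the limit of the $i$th total divided by $m$ (zero if there is no $i$th seed). Then $\sum a_i\le1$. Fix $q$ with $\sum_{i>q}a_i<\varepsilon/10$, and call the first $q$ seeds *heavy*.

For a large constant $q'$ chosen below, delete the end shrubs of seeds $q+1,\dots,q'$. Whatever $q'$ is, this deletes at most $\varepsilon m/5$ vertices. Every non-heavy seed now carries at most $2m/q'$ shrub vertices. We continue to call the tree $T$.

### 4.2 The model

For every bounded $Y$ and constant $\eta>0$, there is a bounded $Y'\supseteq Y$ such that
$$e_G(Y,U\setminus Y')\le\eta m^2\quad\text{for every bounded }U.\tag{10}$$
Here $e_G$ counts adjacent ordered pairs. Indeed, the supremum of $\lim e_G(Y,Y')/m^2$ over bounded $Y'$ is finite by Lemma 3.2, and we take $Y'$ within $\eta/2$ of it. Adding or removing $w$ does not affect this limit.

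Take $L_0\subseteq N(w)$ of size $\lceil(1+80\varepsilon)m\rceil$. Apply (10) repeatedly with $\eta=\varepsilon^2/100$ to obtain $L_0\subseteq L_1\subseteq\dots\subseteq L_{20}=L$, with $w\notin L$. The *level* of $v\in L$ is the least $i$ with $v\in L_i$. Say $|L|\le C_0m$, and choose constants
$$1/q'\ll1/M\ll\xi\ll\gamma\ll\rho\ll\varepsilon,\ 1/C_0,\ 1/q .$$
Apply (10) to $L$ with $\eta=\varepsilon\xi/M$, obtaining a bounded set $\Omega\supseteq L\cup\{w\}$.

Call an edge *stray* if it joins $L_i$ to $\Omega\setminus L_{i+1}$ for some $i<20$. Remove from $G[L]$ all stray edges, and the at most $\varepsilon m$ vertices incident with more than $\varepsilon m$ stray edges.

For $v\in L$, let $f(v)$ be the largest multiple of $\varepsilon$ in $[0,1]$ such that $v$ has at least $(f(v)+2\varepsilon)m$ neighbours outside $\Omega$. Put $f(v)=0$ if there is none.

Apply the degree form of Szemerédi's regularity lemma [7], refining the partition by level and by $f$. After deleting at most $\xi|L|$ vertices and at most $(\rho+\xi)|L|$ further edges at each vertex, we obtain at most $M$ independent *clusters* of equal size $n\ge m/M$. Level and $f$ are constant on each cluster. Every pair of clusters is $\xi$-regular, with density $0$ or at least $\rho$.

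Every remaining vertex $v$ of level below $20$ has degree at least $(\frac23+80\varepsilon-f(v))m$ in this graph. The choice of $\Omega$ gives:

**(E)** For each bounded $U$, all but at most $\xi n$ vertices $v\in L$ with $f(v)>0$ have at least $(f(v)+\varepsilon)m$ neighbours in $G$ outside $U$.

We now define a host $H$. For each cluster $C$, take a set $\hat C$ of $\lfloor(1-\varepsilon)n\rfloor$ vertices with the same level and value of $f$. Join vertices of $\hat C$ and $\hat C'$ independently with probability equal to the density of $(C,C')$. By Chernoff's bound, we can fix an outcome in which, for every $C$ and every set of at most $q+1$ vertices, the union of their neighbourhoods in $\hat C$ has size within $o(m)$ of its expectation.

Call a vertex $v$ of this graph *escaping* if its level is below $20$ and $f(v)>0$. For each escaping $v$, add a private clique $Q_v$ with $\lceil(\frac23+\varepsilon)m\rceil$ vertices, and join $v$ to $\min\{\lfloor f(v)m\rfloor,|Q_v|\}$ of them. Join each vertex of level $20$ completely to a private clique of the same size.

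Let $P$ be the set of vertices of level $0$. Then $(H,P)$ is a host in the sense of Section 2. A vertex of level $i$ has distance at least $i$.

### 4.3 A homomorphism into the model

Give every shrub weight $1/m'$, where $m'\le m$ is the total number of shrub vertices. We choose a feasible placement $\varphi$ and a seed $c$ as follows.

1. If no escaping vertex has distance at most $11$, use Theorem 2.1. No position or route meets a private clique. Let $c$ be the seed at $w$ if there is one, and any seed otherwise.
2. Otherwise, if there is a large seed $c$, use Lemma 2.3. In outcome (b), choose $y$ non-escaping. This is possible because $\|N(Y)\|\le1$ allows only $O(1)$ escaping vertices in $Y$.
3. Otherwise take an escaping $v$ of distance at most $11$. If $v$ has a neighbour outside $Q_v$, apply Lemma 2.4 with $V_2=Q_v$, $\Sigma=\{v\}$ and $z=v$. If not, then $v\in P$, and we use $V_2=Q_v\cup\{v\}$, $\Sigma=\emptyset$ and $z=w$. Let $c$ be the centroid placed at $z$.

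In all cases there are at most $\kappa=2/\varepsilon+5$ positions, and all routes stay within distance $16$. The seed $c$ is not placed in a private clique, and no other seed is at $w$. In cases 2 and 3, every branch at $c$ has mass at most $\frac23$. Declare $c$ heavy as well.

Choose a route for each shrub independently, with probabilities given by a feasible routing. If a link shrub has route $\varphi(s)v_1v_2v_3$, map the two vertices of its bridge to $v_1$ and $\varphi(s)$. We make one exception. If $c$ carries a link shrub, leading to $s'$, map that shrub and its bridge onto an edge of $H$ at $\varphi(s')$, with the root at $\varphi(s')$. The parities in Section 4.1 ensure that we obtain a homomorphism $\psi:T\to H+w$.

Root $T$ at $c$. A vertex is *outer* if it or one of its ancestors is mapped into a private clique, and *inner* otherwise. For an inner vertex $u$, let $F_u$ be the rooted forest formed by the subtrees at its outer children. From now on, "heavy" means inner and heavy.

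For a heavy seed $s$, let $d(s,C)$ be the density between the cluster of $\varphi(s)$ and $C$. If $s$ is at $w$, let it be $1$ when $C$ has level $0$, and $0$ otherwise. For a set $J$ of heavy seeds, put
$$p(J,C)=1-\prod_{s\in J}\bigl(1-d(s,C)\bigr).$$

**Lemma 4.1.** *We can choose $\psi$ so that the following hold.*

*(i) At most $(1-\varepsilon)n+o(m)$ vertices are mapped to each $\hat C$. For every set $J$ of heavy seeds, at most $(1-\varepsilon)p(J,C)n+o(m)$ of these have a neighbour in $J$.*

*(ii) If $F_u$ is nonempty, then $\psi(u)$ is escaping, and $F_u$ has at most $(\frac23+2\varepsilon)m$ vertices and at most $(f(\psi(u))+\varepsilon)m$ roots.*

*Proof.* Apart from the exceptional shrub, the expected number of shrub vertices sent to any vertex of $H$ is at most $m'/m\le1$. We use only a bounded number of random counts. Each is a sum of independent contributions bounded by the shrub sizes, so its variance is at most $m^{3/2}$. By Chebyshev's inequality, we may assume that all are within $o(m)$ of their expectations.

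This gives (i). It also gives the bound on roots in (ii) for heavy seeds. Every other inner vertex has degree less than $\varepsilon m$.

It remains to bound $|F_u|$, and we may assume we are in case 2 or 3. For $u\ne c$, the subtree at $u$ has at most $\frac23m+o(m)$ vertices.

The forest $F_c$ is nonempty only if $c$ is placed at $v$ in case 3. It then consists, apart from $o(m)$ vertices, of shrubs whose seed or root is mapped into $Q_v$. Those mapped entirely into $Q_v$ have expected total size at most $|Q_v|$. Each of the others sends a vertex to $v$, so their expected total size is at most $\sqrt m$. This proves (ii). ∎

## 5. The embedding

We embed each inner vertex in the cluster indicated by $\psi$, or at $w$. Adjacency between clusters refers to the regularised graph, and we use only the edges from $w$ to level $0$. Some end shrubs will be discarded.

**Outer vertices.** Whenever we are about to embed an inner vertex $u$ with $F_u\ne\emptyset$, let $U$ consist of $L$, $w$ and all images used so far. We require the image of $u$ to have at least $(f(\psi(u))+\varepsilon)m$ neighbours outside $U^*$. By (E), this excludes at most $\xi n$ vertices. We then immediately embed $F_u$ in $G-U$, using Lemmas 4.1(ii) and 3.1. This uses no vertex of any cluster.

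We follow this rule throughout, and from now on discuss only inner vertices. Call a neighbour of $u$ *essential* unless it is the root of an end shrub carried by $u$. By construction, the essential neighbours of any vertex are assigned to at most $\kappa+2$ clusters.

**Heavy seeds.** Embed the at most $q+1$ heavy seeds in order of distance from $c$. If $\varphi(c)=w$, embed $c$ at $w$.

When a seed $s$ is reached, the neighbourhoods of the earlier images divide each cluster into at most $2^{q+1}$ cells. A candidate for $s$ is *typical to $C$* if its degree into every cell $E$ of $C$ is within $\xi n$ of $d(s,C)|E|$. By regularity, at most $2^{q+2}\xi n$ candidates fail this for any given $C$. The vertex $w$ is typical to every cluster.

Choose an unused image for $s$ such that:

* it is typical to the cluster of every heavy seed and of every essential neighbour of a heavy seed;
* it is adjacent to the image of its parent, if the parent is heavy;
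* the end shrubs of $s$ rooted in clusters to which it is not typical have total size at most $\sqrt\xi\,m$.

The second condition leaves at least $\rho n/2$ candidates. The first excludes at most $(q+1)(\kappa+3)2^{q+2}\xi n$. By Markov's inequality, the third excludes at most $2^{q+2}\sqrt\xi\,n$. So a choice exists. Discard the end shrubs mentioned in the third condition.

Let $J$ be any set of heavy seeds whose images are typical to $C$. By induction, the intersection and the union of their neighbourhoods in $C$ have sizes within $\gamma n$ of
$$n\prod_{s\in J}d(s,C)\qquad\text{and}\qquad p(J,C)\,n,\tag{11}$$
respectively.

**Bins.** Label each remaining vertex by its cluster $C$, its set $J$ of heavy neighbours, and whether it belongs to a shrub. If a label occurs, then each $s\in J$ has $d(s,C)\ge\rho$ and has an image typical to $C$.

We choose disjoint sets of unused vertices, called *bins*, one for each label that occurs. Each bin will lie in $C$ and in the common neighbourhood of the images of $J$. It will have at least $\gamma n$ more vertices than there are tree vertices with its label.

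First give every label $\lceil2\gamma n\rceil$ suitable vertices. This is possible by (11), since each cluster has at most $2^{q+2}$ labels. It suffices for the non-shrub labels, which occur $o(m)$ times. It also suffices when $|J|\ge2$, since two vertices of a tree have at most one common neighbour.

Next consider the shrub labels with $|J|=1$ in a fixed cluster $C$. Any nonempty set $J'$ of the seeds concerned needs at most $(1-\varepsilon)p(J',C)n+o(m)$ further vertices, by Lemma 4.1(i). By (11), at least $p(J',C)n-2^{q+4}\gamma n$ are available in the union of their neighbourhoods. As $p(J',C)\ge\rho$, Hall's theorem completes these bins. By the first bound in Lemma 4.1(i), enough of $C$ remains for the shrub label with $J=\emptyset$.

**The remaining vertices.** Divide them into connected *blocks*. A block is either a non-heavy seed with all its shrubs, or a single shrub of a heavy seed. Each bridge belongs to the block of its link shrub. Every block has at most $\xi n$ vertices, and edges between different blocks have no end in a shrub.

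Embed one block at a time, always embedding parents before children, and put each vertex in its bin. Every bin always has at least $\gamma n$ free vertices.

When embedding $u$, we require its image to have at least $\rho\gamma n/2$ free neighbours in the bin of each essential non-heavy child. There are at most $(\kappa+2)2^{q+2}$ such bins, and by regularity each excludes at most $\xi n$ candidates.

If $u$ is a seed, we require the same for the roots of its end shrubs, except for shrubs making up at most a $\sqrt\xi$ fraction of their total size. By Markov's inequality this excludes at most $\sqrt\xi\,n$ candidates. We discard the exceptional shrubs.

Between the embedding of a non-heavy parent and that of its child, the child's bin loses at most $\xi n+o(m)$ vertices. Indeed, either the two are in the same block, or the child has a non-shrub label. So every vertex has at least $\rho\gamma n/4$ free candidates in its bin that are adjacent to the image of its parent. Adjacency to heavy neighbours is guaranteed by the bin. Since $\xi\ll\gamma$, all requirements can be met, including the rule for outer vertices.

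In total we have deleted or discarded at most
$$o(m)+\varepsilon m/5+(q+2)\sqrt\xi\,m<\varepsilon m$$
vertices, always in pendant subtrees. We have therefore embedded a subtree of the original tree with at least $(1-\varepsilon)m$ vertices. By the end of Section 3, this extends to the whole tree. This contradiction proves Theorem 1.1. ∎

## References

1. M. Ajtai, J. Komlós and E. Szemerédi, On a conjecture of Loebl, in *Graph Theory, Combinatorics, and Algorithms*, Wiley, 1995.
2. G. Besomi, M. Pavez-Signé and M. Stein, Degree conditions for embedding trees, *SIAM J. Discrete Math.* 33 (2019); arXiv:1805.07338.
3. A. Davoodi, D. Piguet, H. Řada and N. Sanhueza-Matamala, The asymptotic version of the Erdős–Sós conjecture and beyond, arXiv:2603.17755.
4. F. Havet, B. Reed, M. Stein and D. R. Wood, A variant of the Erdős–Sós conjecture, *J. Graph Theory* 94 (2020), 131–158.
5. J. Hladký, J. Komlós, D. Piguet, M. Simonovits, M. Stein and E. Szemerédi, The approximate Loebl–Komlós–Sós conjecture I–IV, *SIAM J. Discrete Math.* 31 (2017).
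6. J. Hyde and B. Reed, Graphs of minimum degree at least $\lfloor d/2\rfloor$ and large enough maximum degree embed every tree with $d$ vertices, *Procedia Comput. Sci.* 223 (2023), 217–222.
7. J. Komlós and M. Simonovits, Szemerédi's regularity lemma and its applications in graph theory, in *Combinatorics, Paul Erdős is Eighty*, Vol. 2, 1996.
8. A. Pokrovskiy, L. Versteegen and E. Williams, Embedding trees using minimum and maximum degree conditions, arXiv:2512.16799.
9. B. Reed and M. Stein, Spanning trees in graphs of high minimum degree with a universal vertex I: An asymptotic result, *J. Graph Theory* 102 (2023); arXiv:1905.09801.
10. B. Reed and M. Stein, Spanning trees in graphs of high minimum degree with a universal vertex II: A tight result, *J. Graph Theory* 102 (2023); arXiv:1905.09806.
11. O. Riordan and A. Scott, A short proof of the Erdős–Sós conjecture, arXiv:2609.15893.
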